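# Central limit theorems for optimal matchings: general weights, unbounded degrees, and the complete graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jing, Lam and Sen proved a central limit theorem (CLT) for the maximum weight matching on random graphs with prescribed bounded degrees and exponential weights. We prove it for every atomless weight law with finite variance and for unbounded degrees, and we identify the limiting variance. If the weight law has connected support, we also prove a CLT on every sequence of bounded-degree graphs, with no girth condition. Finally, we prove the CLT for the minimum-cost perfect matching on the complete graph.

## 1. Introduction

Give the edges of a finite multigraph $G$ independent weights $w_e$ with law $\mu$, and let $w$ denote a generic weight. Let $W(G)$ be the largest weight of a matching. The empty matching is allowed, and loops are never used. Write $\widehat Y=(Y-\mathbb EY)/\sqrt{\operatorname{Var}Y}$.

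### Previous results

Jing, Lam and Sen [11] proved that $\widehat W\Rightarrow\mathcal N(0,1)$ for uniform simple graphs with prescribed, uniformly bounded degrees and $\mu=\mathrm{Exp}(1)$. Their proof uses memorylessness, and they leave other continuous laws open. Cao [5] had treated sparse Erdős–Rényi graphs with exponential weights. Correlation decay on Galton–Watson trees is known in the exponential cases studied in [7]. Kang and Liu [12] proved it under a condition on the support of $\mu$ and a second moment condition on the degrees.

For deterministic bounded-degree graphs, the CLT is known for exponential weights if the girth diverges or the maximum degree is at most three [16, 11]. It is also known on tori for certain absolutely continuous laws [14].

For the minimum-cost perfect matching on $K_n$, Hessler and Wästlund [9] bounded the fluctuations by $O(n^{-1/2})$ in $L^1$ and conjectured a Gaussian limit. Cao [5] proved a CLT for a diluted version, and Mordant [17] proved one for the bipartite problem. The case of $K_n$ is listed as open in [11].

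### New results

Our hypothesis on the weights is

$$\mu\text{ is an atomless law on }\mathbb R,\qquad 0<\mathbb E(w_+^2)<\infty. \tag{H}$$

For each $n$, let $d_1,\dots,d_n\ge1$ be degrees with sum $2m$; isolated vertices play no role. Put $q_n(j)=\frac1{2m}\sum_i d_i\mathbf 1\{d_i=j+1\}$.

**Theorem 1.** Assume (H). Let $G_n$ be either

* (a) the configuration model, with $\sum_i d_i=O(n)$; or
* (b) the uniform simple graph with these degrees, with $\sum_i d_i^2=O(n)$.

Then, averaging over both the graph and the weights, $\operatorname{Var}W(G_n)\asymp n$ and $\widehat{W(G_n)}\Rightarrow\mathcal N(0,1)$. If moreover $q_n(j)\to q(j)$ for every $j$, then $\operatorname{Var}W(G_n)/m\to\sigma^2(q,\mu)$, which is defined in (6).

The main theorem of [11] is case (b) with bounded degrees and exponential weights. The moment condition is necessary, since otherwise $W$ has infinite variance. Atoms cannot be allowed in general: for $\mu=\delta_1$ on random cubic graphs, $W=n/2$ with probability tending to one.

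**Theorem 2.** Assume (H) and that the support of $\mu$ is an interval. Let $G_n$ be any simple graphs with $m\to\infty$ edges, each containing a matching of at least $\rho m$ edges, where $\rho>0$ is fixed. Then $\operatorname{Var}W(G_n)\asymp m$ and $\widehat{W(G_n)}\Rightarrow\mathcal N(0,1)$.

Every graph of maximum degree $D$ qualifies, with $\rho=1/(2D)$.

**Theorem 3.** For even $n$, let $C_n$ be the minimum cost of a perfect matching of $K_n$, with i.i.d. costs that are either uniform on $[0,1]$ or $\mathrm{Exp}(1)$. Then $\operatorname{Var}C_n\asymp1/n$ and $\widehat{C_n}\Rightarrow\mathcal N(0,1)$.

For uniform weights, $W(K_n)$ has the law of $n/2-C_n$. So Theorem 3 gives the CLT for the densest degree sequence, $d_i=n-1$. We do not obtain rates of convergence, or the variance constant in Theorem 3.

### Two standard tools

For a function $f$ of independent variables $(w_e)$, orthogonality and the Efron–Stein inequality give

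$$\sum_e\operatorname{Var}\mathbb E[f\mid w_e]\le\operatorname{Var}f\le\sum_e\mathbb E\operatorname{Var}_e f, \tag{1}$$

where $\operatorname{Var}_e$ is the variance in $w_e$ alone. The triangle inequality gives

$$\|\widehat Y-\widehat Z\|_2\le2\sqrt{\operatorname{Var}(Y-Z)/\operatorname{Var}Y}. \tag{2}$$

Hence $Y_n$ satisfies a CLT if, for every $\varepsilon>0$, some $Z_n$ satisfies a CLT and $\limsup\operatorname{Var}(Y_n-Z_n)/\operatorname{Var}Y_n\le\varepsilon$.

## 2. The cavity recursion for an arbitrary atomless law

In Sections 2 and 3 we replace $w$ by $w_+$, which does not change $W$. Thus $w\ge0$, $\mathbb P(w>0)>0$, and $\mu$ has no atom in $(0,\infty)$.

Let $q\not\equiv0$ be a subprobability measure on $\{0,1,\dots\}$, and put $\phi(s)=\sum_jq(j)s^j$. Consider a Galton–Watson tree with i.i.d. edge weights, in which a vertex has $j$ children with probability $q(j)$. With the remaining probability it is a *hub* and has no children.

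At hubs set $L_v^r=U_v^r=\infty$ for all $r$. At other vertices set $L_v^0=0$, $U_v^0=\infty$, and

$$L_v^{r+1}=\max_u(w_{vu}-U_u^r)_+,\qquad U_v^{r+1}=\max_u(w_{vu}-L_u^r)_+.$$

The maxima run over the children of $v$, and an empty maximum is $0$. By induction, $L^r$ increases, $U^r$ decreases, and $L^r\le U^r$. Let $L\le U$ be the limits at the root.

**Lemma 4.** Almost surely $L=U$. If $X$ is the common value, $X'$ is a copy of it, and $X,X',w$ are independent, then $\mathbb P(w>X+X')>0$.

The idea of comparing extremal solutions through a conserved quantity comes from Wästlund [21] and Kang–Liu [12]. A propagation argument then avoids any condition on the support.

*Proof.* With $w$ independent of the tree, define for $t\ge0$

$$a(t)=\mathbb P(w-U\le t),\qquad b(t)=\mathbb P(w-L\le t).$$

Then $a\ge b$. Both functions are nondecreasing, continuous on $[0,\infty)$, and tend to $1$. The recursion gives

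$$\mathbb P(L\le t)=\phi(a(t)),\qquad \mathbb P(U\le t)=\phi(b(t)). \tag{3}$$

Let $U'$ be an independent copy of $U$. Conditioning on $L$ gives

$$\mathbb P(w>L+U')=(1-a(0))\phi(a(0))+\int_{a(0)}^1(1-s)\phi'(s)\,ds=\int_{a(0)}^1\phi(s)\,ds. \tag{4}$$

Conditioning on $U'$ instead gives $\int_{b(0)}^1\phi$. Since $\phi>0$ on $(0,1]$, we get $a(0)=b(0)$.

If $\phi$ is constant, (3) already shows that $L$ and $U$ have the same law. Otherwise $\phi$ is strictly increasing. Let $\omega=\sup\operatorname{supp}\mu$. The closed set $Z=\{t\ge0:a(t)=b(t)\}$ contains $0$ and all $t\ge\omega$. By (3),

$$a(t)-b(t)=\int_{(t,\infty)}\big[\phi(a(s-t))-\phi(b(s-t))\big]\,\mu(ds).$$

The integrand is continuous and nonnegative. Therefore

$$t\in Z,\quad s\in\operatorname{supp}\mu,\quad s>t\quad\Longrightarrow\quad s-t\in Z. \tag{5}$$

Fix $0\le x<\omega$. The support has uncountably many points above $x$, so it contains $s'>s>x$ with $\delta=s'-s$ arbitrarily small. If $t\in Z$ and $t\le x$, two applications of (5) give $s'-(s-t)=t+\delta\in Z$. Starting from $0$, we reach a point of $Z$ within $\delta$ of $x$. Hence $x\in Z$, and $a=b$.

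So $L$ and $U$ have the same law, and $L\le U$ forces $L=U$ almost surely.

If $\mathbb P(w>X+X')=0$, then (4) gives $a(0)=1$. This means that $w\le X$ almost surely, while $\mathbb P(X=0)=\phi(1)>0$. That contradicts $\mathbb P(w>0)>0$. ∎

**The limiting variance.** Take two independent trees, with root values $X_1,X_2$, and an independent weight $w$. Put

$$g(x)=\mathbb E(w-x-X)_+,\qquad \Psi=(w-X_1-X_2)_+-g(X_1)-g(X_2).$$

Declare each tree edge *old* independently with probability $t$. The *old cluster* of a root consists of the vertices joined to it by old edges. It also records the weights of those edges, and the number of children or hub status of each of its vertices. Let $\mathcal G_t$ be generated by $w$ and the two old clusters. Define

$$v(t)=\operatorname{Var}\mathbb E[\Psi\mid\mathcal G_t],\qquad \sigma^2(q,\mu)=\int_0^1v(t)\,dt. \tag{6}$$

We have $v(t)\ge\operatorname{Var}f(w)$, where $f(s)=\mathbb E(s-X_1-X_2)_+$. The function $f$ is strictly increasing on the open ray above $\operatorname{ess\,inf}(X_1+X_2)$. On this ray $\mu$ is atomless, and it has positive mass by Lemma 4. Hence $\sigma^2>0$.

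## 3. Proof of Theorem 1

It suffices to work along subsequences on which $q_n(j)\to q(j)$ for every $j$. Since $m=O(n)$, at least half the vertices have degree bounded by a constant, so $q\not\equiv0$. We prove that

$$\frac{W-\mathbb EW}{\sqrt m}\Rightarrow\mathcal N(0,\sigma^2),\qquad \frac{\operatorname{Var}W}m\to\sigma^2. \tag{7}$$

We start with the configuration model and localize martingale increments, in the manner of Kesten and Lee [13]. This needs no rate of correlation decay. A martingale CLT was used for subcritical configuration models in [3].

### 3.1. Switchings and the martingale

A *configuration* $G$ is a pairing of the $2m$ half-edges with a weight on each pair. Let $\xi=(h_1,h_2,w)$ be a weighted pair. Let $h_3,h_4$ be the partners of $h_1,h_2$ in $G$, and let $w',w''$ be the weights of $h_1h_3$ and $h_2h_4$.

Define $G^\xi$ by replacing these two edges with $h_1h_2$, of weight $w$, and $h_3h_4$, of weight $w'$. If $h_1h_2$ is already an edge, just change its weight to $w$. In either case,

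$$|W(G^\xi)-W(G)|\le w+w'+w''. \tag{8}$$

Suppose $G$ is the configuration model conditioned to contain some given weighted pairs avoiding $h_1,h_2$. Each possible pairing of $G^\xi$ has exactly one preimage for each possible $h_3$. So $G^\xi$ is the model conditioned to contain those pairs and $\xi$, and it is independent of $h_3$.

Reveal the weighted edges $\xi_1,\dots,\xi_m$ in uniformly random order, with random orientations. Let $\mathcal F_k=\sigma(\xi_1,\dots,\xi_k)$ and

$$Y_k=\mathbb E[W\mid\mathcal F_k]-\mathbb E[W\mid\mathcal F_{k-1}],\qquad V_k=\mathbb E[Y_k^2\mid\mathcal F_{k-1}].$$

Given $\mathcal F_{k-1}$, sample independently a completion $G$ and a copy $\xi$ of $\xi_k$. Put $\Delta=W(G^\xi)-W(G)$. By the preceding paragraph, $Y_k$ and $\mathbb E[\Delta\mid\mathcal F_{k-1},\xi]$ have the same conditional law given $\mathcal F_{k-1}$.

By (8) and Jensen's inequality, $V_k\le9\mathbb Ew^2$, and the variables $Y_k^2$ are uniformly integrable over all $n$ and $k$. This gives Lindeberg's condition for the array $Y_k/\sqrt m$.

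**Lemma 5.** If $k/m\to t\in(0,1)$, then $V_k\to v(t)$ in $L^2$.

Given the lemma, bounded convergence yields

$$\frac1m\sum_kV_k=\int_0^1V_{\lceil tm\rceil}\,dt\longrightarrow\sigma^2\quad\text{in }L^1.$$

The martingale CLT [8, Chapter 3] then gives (7) in case (a).

### 3.2. Proof of Lemma 5

Given $\mathcal F_{k-1}$, sample independently four completions $G_1,\dots,G_4$ and two copies $\xi,\xi'$ of $\xi_k$. Let $\Delta_1,\Delta_2$ be the increments from inserting $\xi$ into $G_1,G_2$. Let $\Delta_3,\Delta_4$ be those from inserting $\xi'$ into $G_3,G_4$. Then

$$\mathbb EV_k=\mathbb E\Delta_1\Delta_2,\qquad \mathbb EV_k^2=\mathbb E\Delta_1\Delta_2\Delta_3\Delta_4. \tag{9}$$

By (8), these products are dominated by polynomials in independent weights that have degree at most two in each weight. They are therefore uniformly integrable. It remains to find their limiting laws.

*Step 1: the neighborhoods.* Choose $K_n\to\infty$ so slowly that $\sum_{j<K_n}|q_n(j)-q(j)|\to0$. Call a vertex a hub if its degree exceeds $K_n$. Call the edges $\xi_1,\dots,\xi_{k-1}$ old.

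Fix $r\ge1$. For a half-edge $h$, let $T_h$ be the breadth-first exploration to depth $r$ from the vertex of $h$ that does not use $h$ and stops at hubs. In each of the four completions, explore $T_{h_1},\dots,T_{h_4}$ for the half-edges involved in its switching.

The completions can be generated from a uniform set of $2(k-1)$ old half-edges, one uniform pairing of that set, and four independent uniform pairings of its complement. Reveal these choices only when they are needed.

After any bounded number of steps, the next partner revealed is within $o(1)$, in total variation, of a uniform half-edge. Each further half-edge inspected at its vertex is old with conditional probability $t+o(1)$. By the choice of $K_n$, the offspring law, including hub status, converges in total variation to that of Section 2. So the number of steps is tight. The probability that a newly revealed partner lies at a previously visited non-hub vertex tends to zero.

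Consequently, with probability $1-o(1)$, the explorations can be coupled to equal the first $r$ levels of the following trees.

* Each is a tree of Section 2, with edges old with probability $t$.
* The copies of $T_{h_1}$ in $G_1,G_2$ share their old cluster and are conditionally independent given it. The same holds for $T_{h_2}$, and for the corresponding trees in $G_3,G_4$.
* There is no other dependence, and the trees are independent of the weights in (8).

Within each completion, the four trees are disjoint except at hubs and contain no switched edge.

*Step 2: removing hubs.* Consider one completion $G$ and its inserted edge $\xi$. Let $S$ be the set of edges at hubs that belong to one of the four trees or are removed or inserted by the switching. Choose optimal matchings of $G$ and $G^\xi$ by a fixed rule. We claim that both avoid $S$ with probability $1-o(1)$.

Each matching has at most $2m/K_n=o(m)$ edges at hubs. Fix $K$. Call a half-edge *exposed* if it belongs to such an edge, or if its vertex is joined to such an edge by a path of length at most $r$ whose vertices all have degree at most $K$. Each of $G$ and $G^\xi$ has $o(m)$ exposed half-edges.

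Given $G$, the old edges form a uniform subset of its edges, so each $h_i$ is uniform among all half-edges. Given $G^\xi$, the old edges followed by $\xi$ form a uniform sequence of oriented edges. Then $h_3$ is uniform among the non-old half-edges other than $h_1$, and $h_4$ is its partner in $G^\xi$. So again each $h_i$ is uniform.

Hence, with probability $1-o(1)$, no $h_i$ is exposed in either configuration. By Step 1, the largest non-hub degree in the four trees is tight. Letting $K\to\infty$ proves the claim.

*Step 3: the increment.* On these events $\Delta=W(G^\xi-S)-W(G-S)$. The two graphs here arise from a common graph by adding at most two edges to it.

Put $B(u,H)=W(H)-W(H-u)\ge0$. Considering how $u$ is matched gives

$$B(u,H)=\max_{uv\in E(H),\,v\ne u}\big(w_{uv}-B(v,H-u)\big)_+.$$

Adding an edge $uv$ of weight $s$ to $H$ raises $W$ by $(s-B(u,H)-B(v,H-u))_+$.

Add the switched edges one at a time. By induction along the disjoint trees, every value of $B$ that occurs at a non-hub root of $T_{h_i}$ lies in $[L_i^r,U_i^r]$, the bounds of Section 2 computed on that tree. Deleting an edge at a hub has the same effect as giving the hub the value $\infty$. Therefore $\Delta$ is within $2\sum_i(U_i^r-L_i^r)$ of

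$$(w-L_1^r-L_2^r)_++(w'-L_3^r-L_4^r)_+-(w'-L_1^r-L_3^r)_+-(w''-L_2^r-L_4^r)_+, \tag{10}$$

where the sum runs over the non-hub roots.

Let $n\to\infty$ and then $r\to\infty$. By Lemma 4, $(\Delta_1,\dots,\Delta_4)$ converges in law, and each limit is (10) with $X_i$ in place of $L_i^r$.

The first two limits are conditionally independent given $\mathcal G_t$. Averaging over $X_3,X_4,w',w''$ shows that each has conditional mean $\mathbb E[\Psi\mid\mathcal G_t]+\mathbb Eg(X)$. This equals $\mathbb E[\Psi\mid\mathcal G_t]-\mathbb E\Psi$. The last two limits form an independent copy of the first two. So (9) gives $\mathbb EV_k\to v(t)$ and $\mathbb EV_k^2\to v(t)^2$. ∎

### 3.3. Simple graphs

Assume $\sum_i d_i^2=O(m)$. The uniform simple graph is the configuration model conditioned on the event $\mathcal S$ that it is simple. Janson [10] proved that $\liminf\mathbb P(\mathcal S)>0$ under this assumption. We show that

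$$|\operatorname{Cov}(f(W),\mathbf 1_{\mathcal S})|=O(1)\quad\text{uniformly over 1-Lipschitz }f. \tag{11}$$

Apply the identities

$$\mathbf 1\{k=0\}=\sum_j(-1)^j\binom kj,\qquad \mathbf 1\{k\le1\}=\sum_j(-1)^j(1-j)\binom kj$$

to the loop counts and the edge multiplicities respectively. Multiplying them gives

$$\mathbf 1_{\mathcal S}=\sum_\Pi c(\Pi)\mathbf 1\{\Pi\subseteq G\},\qquad |c(\Pi)|=\prod_{u<v}|\Pi_{uv}-1|.$$

Here $\Pi$ runs over partial pairings, and $\Pi_{uv}$ counts its pairs joining $u$ to $v$. If $|\Pi|=k$, then

$$\mathbb P(\Pi\subseteq G)=\prod_{i=1}^k(2m-2i+1)^{-1}\le(e/m)^k.$$

Inserting the pairs of $\Pi$ by $k$ switchings and using (8) gives

$$\big|\mathbb E[f(W)\mid\Pi\subseteq G]-\mathbb Ef(W)\big|\le3k\,\mathbb Ew\le3\cdot2^k\,\mathbb Ew.$$

At most $\prod_{u\le v}(d_ud_v)^{\Pi_{uv}}/\Pi_{uv}!$ partial pairings have given multiplicities. Put $x_{uv}=2e\,d_ud_v/m$. Since $\sum_j|j-1|x^j/j!\le1+x^2e^x$, the left side of (11) is at most

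$$3\,\mathbb Ew\,\prod_ue^{x_{uu}}\prod_{u<v}\big(1+x_{uv}^2e^{x_{uv}}\big).$$

This is bounded, because $\sum_{u,v}x_{uv}^2=(\sum_ux_{uu})^2=O(1)$.

So conditioning on $\mathcal S$ moves the law of $W$ by $O(1)$ in Wasserstein distance. In particular the mean moves by $O(1)$, and the first statement of (7) transfers.

By (7), $(W-\mathbb EW)^2/m$ is uniformly integrable in the configuration model. It remains so after conditioning on $\mathcal S$, so the variance limit transfers too. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Replace the negative weights, if any, by independent uniform variables on $[-1,0]$. This preserves $W$ and the hypotheses. The weights are now bounded below, and $\mathbb Ew^2<\infty$. Let $M$ be the almost surely unique optimal matching of $G$.

Let $G_K$ consist of the edges of $G$ whose endpoints both have degree at most $K$. Put

$$F=\frac1\beta\log\sum_{N}\exp\Big(\beta\sum_{e\in N}(w_e\wedge K)\Big),$$

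where the sum runs over matchings of $G_K$. From now on $N$ denotes a random matching chosen, given the weights, with probability proportional to its summand.

Lam and Sen [15, Theorem 1.1] proved that such a free energy satisfies a CLT along bounded-degree graphs with $|E|\to\infty$ and $|V|=O(|E|)$, for nondegenerate i.i.d. weights with finite fourth moment. For fixed $\beta$ and fixed large $K$, this applies to $F$ after discarding isolated vertices, because $G_K$ has at least $\rho m-2m/K$ edges. We will compare $W$ with $F$.

### 4.1. The optimum is close to a Gibbs sample

**Proposition 6.** Let $\mu$ be atomless with $\mathbb Ew^2<\infty$, and let $\varepsilon>0$. For every sufficiently large $K$ there is $\beta$ such that $\mathbb E|M\triangle N|\le\varepsilon m$ for every simple graph with $m$ edges.

Along a long component of $M\triangle N$, the alternating sums of the weights stay bounded. This forces their averages on the two sides of a typical edge to be almost equal, which almost determines that edge's weight. Excluding disagreements by varying one weight is an idea used in infinite volume in [18, 14].

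*Proof.* Fix $\eta\in(0,1)$ and an integer $J\ge1$. Put $R=4^J$ and $Q=\sup_x\mu[x-\eta,x+\eta]$. Write $w_{-e}$ for the weights other than $w_e$.

*Anticoncentration.* For every edge $e$ and every measurable $\psi$,

$$\mathbb P\big(e\in M\triangle N,\ |w_e-\psi(M,N,w_{-e})|\le\eta\big)\le2Q. \tag{12}$$

To see this, fix $w_{-e}$. The best matching containing $e$ and the best matching avoiding $e$ do not depend on $w_e$. Neither do the Gibbs laws conditioned on $e\in N$ and on $e\notin N$. So each of the cases $e\in M\setminus N$ and $e\in N\setminus M$ contributes at most $Q$.

*Defects.* Call an edge *defective* if at least one of the following holds.

* It lies in $M\setminus E(G_K)$.
* Its weight exceeds $K$.
* It lies on a path or cycle $S\subseteq G_K$ with at most $2R$ edges, such that $N\triangle S$ is a matching whose truncated weight exceeds that of $N$ by more than $\eta$.

For a fixed $S$, the last event has probability at most $e^{-\beta\eta}$, because $N\mapsto N\triangle S$ is injective. So the expected number of defective edges is at most $\theta m$, where

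$$\theta=2/K+\mathbb P(w>K)+C(K,R)e^{-\beta\eta}.$$

The components of $M\triangle N$ are alternating paths and cycles. Keep each component with at most $2R$ edges as one *whole piece*. Cut every other component into paths with between $R$ and $2R$ edges, by a rule depending only on $(M,N)$.

A piece is *clean* if it has no defective edge. The pieces that are not clean contain at most $2R\theta m$ edges in expectation.

*Clean whole pieces.* For such a piece $S$, both $M\triangle S$ and $N\triangle S$ are matchings. Hence

$$0\le w(M\cap S)-w(N\cap S)\le\eta.$$

By (12), these pieces contain at most $2Qm$ edges in expectation.

*Clean cut pieces.* Let $e_1,\dots,e_p$ be such a path. For $0\le i\le p$, put $s_i=\sum_{j\le i}\pm w_{e_j}$, with sign $+$ on $M$ and $-$ on $N$.

A subpath that begins and ends with $M$-edges can be flipped in $M$, so its signed sum is at least $0$. A subpath that begins and ends with $N$-edges can be flipped in $N$, so its signed sum is at most $\eta$. Any subpath can be brought to either form, or emptied, by dropping end edges. Therefore

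$$|s_j-s_i|\le|w_{e_{i+1}}|+|w_{e_j}|+1\qquad(i<j).$$

Let $z_i$ be $s_i$ minus the average of $s_0,\dots,s_p$, and extend $z$ by zero to $\mathbb Z$. With norms taken in $\ell^2(\mathbb Z)$,

$$\|z\|^2=\frac1{p+1}\sum_{i<j}(s_j-s_i)^2\le3\sum_{i=1}^p(1+w_{e_i}^2).$$

Put $\bar z_\ell(i)=\ell^{-1}\sum_{j=0}^{\ell-1}z_{i+j}$ and $D_\ell(i)=\bar z_\ell(i)-\bar z_\ell(i-\ell)$. The parallelogram identity gives $\|D_\ell\|^2=4(\|\bar z_\ell\|^2-\|\bar z_{2\ell}\|^2)$. Summing over $\ell=1,2,4,\dots,2^{J-1}$ yields

$$\sum_\ell\|D_\ell\|^2\le12\sum_{i=1}^p(1+w_{e_i}^2). \tag{13}$$

Call $e_i$ *inner* if $2^{J-1}\le i\le p+1-2^{J-1}$. At most a fraction $2^{-J}$ of the edges of the piece are not inner. For an inner edge,

$$D_\ell(i)=\frac1\ell\sum_{j=0}^{\ell-1}(s_{i+j}-s_{i+j-\ell}),$$

and $w_{e_i}$ has coefficient $\pm1$ in this expression. So (12) applies to the event $|D_\ell(i)|\le\eta$.

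Average the inequality $1\le\mathbf 1\{|D_\ell(i)|\le\eta\}+D_\ell(i)^2/\eta^2$ over the $J$ scales, and sum it over all inner edges. Using (12) and (13), and adding the other contributions, we obtain

$$\frac{\mathbb E|M\triangle N|}m\le4Q+2^{-J}+\frac{12(1+\mathbb Ew^2)}{J\eta^2}+2R\theta.$$

Since $\mu$ is atomless, $Q\to0$ as $\eta\to0$. Choose $\eta$, then $J$, then $K$, and finally $\beta$. ∎

### 4.2. The variance of $W-F$

Fix $w_{-e}$ and vary $t=w_e$. There is a threshold $c_e$ such that, apart from a tie, $e\in M$ exactly when $t>c_e$. The Gibbs probability $p_e(t)$ that $e\in N$ is nondecreasing in $t$. Put

$$u_e(t)=|\mathbf 1\{t>c_e\}-p_e(t)|.$$

The function $W-F$ is 1-Lipschitz in $t$, and $|\partial_t(W-F)|=u_e(t)$ for almost every $t<K$. Also $\mathbb E\int u_e\,d\mu=\mathbb P(e\in M\triangle N)$. The superlevel sets of $u_e$ are intervals, since $u_e$ is nondecreasing up to $c_e$ and nonincreasing afterwards.

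Fix $\delta>0$. Choose a compact interval $I\subseteq\operatorname{supp}\mu$ of positive length such that, for independent weights $w,w'$,

$$\mathbb E\big[(w-w')^2;\ \{w,w'\}\not\subseteq I\big]\le\delta.$$

Subintervals of $I$ of any fixed positive length have $\mu$-mass bounded below. So there is $C_\delta$ such that $|I|\,|A\cap I|\le\delta+C_\delta\mu(A)$ for every interval $A$. Integrating this over the superlevel sets of $u_e$ gives

$$\Big(\int_Iu_e\,dt\Big)^2\le|I|\int_Iu_e\,dt\le\delta+C_\delta\int u_e\,d\mu.$$

For $K>\max I$, inequality (1) now yields

$$\operatorname{Var}(W-F)\le\delta m+\tfrac12C_\delta\,\mathbb E|M\triangle N|.$$

By Proposition 6, suitable $K$ and $\beta$, independent of the graph, make this at most $2\delta m$.

### 4.3. The variance of $W$

The bound $\operatorname{Var}W=O(m)$ follows from (1).

The matching $M$ is maximal among the edges of positive weight. It therefore has at least half as many edges as any matching of positive edges. So $\mathbb E|M|\ge2\alpha m$, where $\alpha=\rho\,\mathbb P(w>0)/4$. Hence at least $\alpha m$ edges satisfy $\mathbb P(e\in M)\ge\alpha$.

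Choose $t_1<t_2$ with $\mathbb P(w>t_1)=\alpha/2$ and $\mathbb P(w>t_2)=\alpha/4$. For each of these edges, $\mathbb P(c_e<t_1)\ge\alpha/2$. So the nondecreasing function $t\mapsto\mathbb E[W\mid w_e=t]$ rises by at least $\alpha(t_2-t_1)/2$ between $t_1$ and $t_2$. Its variance under $\mu$ is thus bounded below by a positive constant.

By (1), $\operatorname{Var}W\ge cm$ for some $c>0$. Theorem 2 follows from (2), Section 4.2, and the CLT for $F$. ∎

## 5. Proof of Theorem 3

Let the costs $x_e$ be uniform on $[0,n]$. For $\lambda\in(0,\infty]$, let $A_\lambda$ be the minimum, over all matchings, of the cost plus $\lambda/2$ times the number of unmatched vertices. Let $M_\lambda$ be the minimizer. Thus $A_\infty=nC_n$ in the uniform case.

Define $A_\lambda^*$ in the same way from the costs $x_e^*=-n\log(1-x_e/n)\ge x_e$, which are exponential with mean $n$. We use three published results.

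* **(A)** For fixed $\lambda<\infty$, $\widehat{A_\lambda^*}\Rightarrow\mathcal N(0,1)$ (Cao [5, Theorem 2.2]).
* **(B)** $\mathbb EA_\infty^*/n\to\pi^2/12$ (Wästlund [20]).
* **(C)** The local weak limit of $(K_n,x)$ is the Poisson weighted infinite tree [2]. This tree has a perfect matching $M_*$, a measurable function of the costs, with the following property. Every spatially invariant (that is, involution invariant) random perfect matching whose edge at the root has expected cost at most $\pi^2/6$ equals $M_*$ almost surely. Optimality and uniqueness are due to Aldous [1, Proposition 18], and measurability to Bandyopadhyay [4].

### 5.1. A uniform moment bound

**Lemma 7.** Uniformly in $n$ and $\lambda\le\infty$, we have $\mathbb E\sum_{e\in M_\lambda}x_e^4\le Cn$.

We obtain short augmenting paths from expansion, as Talagrand [19] and Frieze–Sorkin [6] did in the bipartite case.

*Proof.* Put $\ell_s=\log(en/s)$ and $a=1000$. Let $\mathcal E$ be the event that both of the following hold.

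1. Every set of $s\le n/20$ vertices has more than $9s$ outside neighbors along edges of cost at most $a\ell_s$.
2. Any two disjoint sets of at least $n/20$ vertices are joined by an edge of cost at most $a$.

A union bound gives

$$\mathbb P(\mathcal E^c)\le\sum_{1\le s\le n/20}e^{10s\ell_s-as\ell_s/2}+4^ne^{-an/400}=O(n^{-20}).$$

Work on $\mathcal E$. We claim that a matching with at least $2j$ unmatched vertices can be enlarged by one edge at an extra cost of at most $3a\ell_j^2$.

Grow two disjoint alternating forests, each rooted at $j$ unmatched vertices. Call the vertices at even depth *outer*. Suppose each forest has $s$ outer vertices, with $j\le s\le n/20$. Then each has at most $2s$ vertices.

Extend the two forests in turn. At each turn they occupy at most $6s$ vertices together. By property 1, the outer set being extended has at least $3s$ neighbors outside both forests, along edges of cost at most $a\ell_j$. If one of these neighbors is unmatched, we have an augmenting path. Otherwise they lie on at least $s$ distinct matching edges disjoint from both forests, and we attach $s$ of those edges. One round thus doubles $s$.

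If no augmenting path has appeared, then $s>n/20$ after at most $\log_2(n/j)$ rounds. Property 2 then joins the two outer sets and gives an augmenting path. In every case the path has at most $2\log_2(n/j)+1\le3\ell_j$ new edges, each of cost at most $a\ell_j$. This proves the claim.

The matching $M_\lambda$ is the cheapest matching of its size. Delete its $k$ most expensive edges and restore its size by $k$ augmentations. This shows that the deleted edges cost at most

$$3a\sum_{j\le k}\ell_j^2\le Ck\ell_k^2$$

in total. So on $\mathcal E$ the $k$th largest cost in $M_\lambda$ is at most $C\ell_k^2$. Since $\sum_{k\le n}\ell_k^8=O(n)$, the required bound holds on $\mathcal E$. Off $\mathcal E$, the sum is at most $n^5$. ∎

### 5.2. The diluted matching is close to the perfect matching

We claim that

$$\lim_{\lambda\to\infty}\limsup_{n\to\infty}\frac1n\mathbb E|M_\infty\triangle M_\lambda|=0. \tag{14}$$

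Otherwise there is a sequence with $n,\lambda\to\infty$ along which this ratio stays bounded away from zero. By (B),

$$\mathbb EA_\lambda\le\mathbb EA_\infty\le(\pi^2/12+o(1))n.$$

So vertex $1$ is unmatched in $M_\lambda$ with probability $O(1/\lambda)$. In either matching, the expected cost of its edge is at most $\pi^2/6+o(1)$.

Pass to a subsequence along which $(K_n,x,M_\infty,M_\lambda)$, rooted at vertex $1$, converges locally weakly. The limit is the Poisson weighted infinite tree with two matchings. It is involution invariant, being a local weak limit of uniformly rooted finite graphs.

By Markov's inequality, the costs of the matching edges at the root are tight. So both limiting matchings cover the root, and by invariance both are perfect. By Fatou's lemma, each has expected root cost at most $\pi^2/6$. By (C), both equal $M_*$.

Using tightness again, the probability that vertex $1$ has different partners in $M_\infty$ and $M_\lambda$ tends to zero. This probability is at least $\mathbb E|M_\infty\triangle M_\lambda|/n$, a contradiction.

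### 5.3. Comparison of fluctuations

Fix an edge $e$ and all the other costs. There is a threshold $c_\lambda\in[0,n]$ such that, as a function of $x_e\in[0,n]$,

$$A_\lambda=\text{const}-(c_\lambda-x_e)_+.$$

Almost surely, $e\in M_\lambda$ exactly when $x_e<c_\lambda$. Integrating over $x_e$ and using the symmetry of the edges gives

$$\mathbb E\sum_{f\in M_\lambda}x_f^4=\frac{n-1}{10}\,\mathbb Ec_\lambda^5,\qquad \mathbb E|M_\infty\triangle M_\lambda|=\frac{n-1}2\,\mathbb E|c_\infty-c_\lambda|.$$

By Lemma 7, $\bar c=\max(c_\infty,c_\lambda)$ has uniformly bounded fifth moment.

The difference $(c_\infty-x)_+-(c_\lambda-x)_+$ vanishes for $x>\bar c$ and has absolute value at most $|c_\infty-c_\lambda|$. So (1) and the Cauchy–Schwarz inequality give

$$\operatorname{Var}(A_\infty-A_\lambda)\le\frac n2\,\mathbb E\big[\bar c\,|c_\infty-c_\lambda|^2\big]\le\frac n2\,(\mathbb E\bar c^{\,5})^{1/2}\,(\mathbb E|c_\infty-c_\lambda|)^{1/2}.$$

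Together with (14), this yields

$$\lim_{\lambda\to\infty}\limsup_{n\to\infty}\frac1n\operatorname{Var}(A_\infty-A_\lambda)=0. \tag{15}$$

In the same way, $\operatorname{Var}A_\infty\le\frac n2\mathbb Ec_\infty^3=O(n)$.

For the lower bound, $\mathbb P(e\in M_\infty)=1/(n-1)$ gives $\mathbb Ec_\infty\ge1$. So the function $x\mapsto\mathbb E(c_\infty-x)_+$ is at least $1/2$ on $[0,1/2]$. By the fifth moment bound, it is at most $1/4$ on $[n/2,n]$ when $n$ is large. Hence $\operatorname{Var}\mathbb E[A_\infty\mid x_e]\ge1/(64n)$, and (1) gives $\operatorname{Var}A_\infty\asymp n$.

Finally, $0\le x_e^*-x_e\le x_e^2/n$ whenever $x_e\le n/2$. The edges of $M_\lambda$ cost at most $\lambda$, so $0\le A_\lambda^*-A_\lambda\le\lambda^2/2$ for $n\ge2\lambda$. Thus (15) holds with $A_\lambda^*$ in place of $A_\lambda$. By (A) and (2), $\widehat{A_\infty}\Rightarrow\mathcal N(0,1)$. This proves the theorem for uniform costs.

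On $\mathcal E$, the cost bounds in the proof of Lemma 7 give, for large $n$,

$$0\le A_\infty^*-A_\infty\le\frac1n\sum_{e\in M_\infty}x_e^2=O(1).$$

Also, $A_\infty^*$ is at most the cost of a fixed perfect matching, whose fourth moment is $O(n^8)$. Since $\mathbb P(\mathcal E^c)=O(n^{-20})$, the Cauchy–Schwarz inequality gives $\|A_\infty^*-A_\infty\|_2=O(1)$. The theorem for exponential costs follows. ∎
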